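\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ad}{{\mathbf A}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\cur}[1]{\mathcal{#1}}

\title[The Hasse principle for simply connected surfaces]{Low degree points on hypersurfaces over function fields and the Hasse principle for simply connected surfaces}
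\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over every global function field $K$, and in every sufficiently large degree, there is a smooth surface in $\PP^3_K$ which has no rational point although its Brauer--Manin set is non-empty. These surfaces are simply connected, so the \'etale Brauer--Manin obstruction does not explain the absence of points either. They can moreover be chosen to remain counter-examples over all extensions of $K$ up to any given degree. The proof is elementary and unconditional, and rests on a Bertini theorem which prescribes all the points of low degree on a smooth hypersurface. We also obtain surfaces with the same behaviour and a prescribed fundamental group.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A basic problem in the arithmetic of varieties over a global field $K$ is to understand to what extent the existence of rational points is governed by local information. For a smooth projective variety $X/K$, global reciprocity and descent along finite \'etale covers cut out subsets
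\[ X(K)\subset X(\Ad_K)^{\et,\Br}\subset X(\Ad_K)^{\Br}\subset X(\Ad_K) \]
of the space of adelic points, and one would like to know when the non-emptiness of one of these forces that of $X(K)$. Skorobogatov showed in \cite{Sko99} that the Brauer--Manin set $X(\Ad_K)^{\Br}$ is not enough in general, and Poonen in \cite{Poo10} did the same for the \'etale Brauer--Manin set, using threefolds. Surfaces with this property were later found in \cite{HS14} and \cite{CPS16}. All of these varieties are fibred over a curve of positive genus with finitely many rational points. This is how $X(K)$ is kept under control, and it makes their geometric fundamental groups infinite.

It is much harder to find simply connected examples, because there are so few ways of showing that a simply connected variety has few rational points. Over number fields, Sarnak and Wang \cite{SW95} and Poonen \cite{Poo01} constructed hypersurfaces and complete intersections of dimension at least three assuming Lang's conjectures, and Smeets \cite{Sme17} gave examples assuming the $abc$ conjecture. Unconditional examples were obtained by Kebekus, Pereira and Smeets \cite{KPS22}. They are fourfolds over suitable global fields of positive characteristic, and their construction depends on an orbifold version of the Mordell conjecture. In dimension two, Valloni \cite{Val26} has recently shown that the Brauer--Manin obstruction does not control \emph{weak approximation} on a certain supersingular K3 surface in characteristic $2$; that surface has a dense set of rational points.

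Here we settle the problem for the Hasse principle over every global function field, and in dimension two. No smaller dimension is possible, since a simply connected curve is a conic.

\begin{theoremu}[\ref{main}]
Let $K$ be a global function field and $\delta\geq1$ an integer. For every sufficiently large $d$ there is a smooth surface $X\subset\PP^3_K$ of degree $d$ such that:
\begin{enumerate}
\item $X(L)=\emptyset$ for every extension $L/K$ of degree at most $\delta$;
\item $X_L(\Ad_L)^{\et,\Br}\neq\emptyset$ for every finite extension $L/K$.
\end{enumerate}
\end{theoremu}

We also show that the fundamental group has no bearing on the matter: any group which occurs for a smooth projective variety with a rational point also occurs for a surface satisfying (1) and (2).

The adelic points on $X$ come from a singular curve $Z\subset X$, geometrically a grid of lines on a quadric. Curves of this kind, and the observation that they can violate the Hasse principle without any Brauer--Manin obstruction, are due to Harpaz and Skorobogatov \cite{HS14}. The difficulty is to put $Z$ inside a simply connected surface without creating rational points, and it is for steps of this sort that \cite{SW95} and \cite{Poo01} appeal to Lang's conjectures. We replace them by the following result. A subscheme of $\PP^n_K$ will be called \emph{admissible} if it satisfies the condition of Kleiman and Altman \cite{KA79} for lying on a smooth hypersurface (see Definition \ref{adm}). Nodal curves in $\PP^3_K$ are admissible.

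\begin{theoremu}[\ref{bertini}]
Let $n\geq2$, let $Z\subset\PP^n_K$ be an admissible closed subscheme, and let $\delta\geq1$. For every sufficiently large $d$ there is a smooth hypersurface $X\supset Z$ of degree $d$ such that every closed point of $X$ of degree at most $\delta$ lies on $Z$, and such that $X(L)\setminus Z(L)$ is finite for every finite separable extension $L/K$.
\end{theoremu}

These hypersurfaces have equations of the form
\[ \sum_{\alpha}\varphi_\alpha(x_0,\ldots,x_n)\,A_\alpha(x_0^N,\ldots,x_n^N)^Q=0, \]
where the $\varphi_\alpha$ vanish on $Z$, $Q$ is a fixed power of the characteristic, and $N$ is large. A rational point $x$ outside $Z$ gives a linear relation among the $\varphi_\alpha(x)$ with coefficients in the subfield $K^Q$. We arrange that all such relations satisfy $n$ independent linear equations, whose height is bounded linearly in the height $h(x)$ and independently of $N$. These equations confine $(x_0^N:\cdots:x_n^N)$ to a finite set, and hence bound its height $Nh(x)$ in the same way. For large $N$ this forces $h(x)=0$. Linear dependence over $K^Q$ is a familiar tool in positive characteristic, see for example \cite{GV87}. Equations involving large powers were used to construct complex hyperbolic hypersurfaces in \cite{MN96}, and the step of confining a point to a finite fibre over a Grassmannian has a counterpart in Brotbek's proof of the Kobayashi conjecture \cite{Bro17}. The method gives no information over number fields, and the degrees it requires are very large.

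The article is arranged as follows. In \S\ref{heights} we collect some estimates for heights, and in \S\ref{relations} we bound the height of the relations over $K^Q$ between given elements of $K$. In \S\ref{bert} we combine these to prove the Bertini theorem. In \S\ref{grids} we construct the curve $Z$ and study its adelic points. The counter-examples are then assembled in \S\ref{counter}.

\subsection*{Notations and conventions}

We fix a global function field $K$ of characteristic $p$, with field of constants $k=\F_q$ and genus $g$, and an algebraic closure $\Kb$. Finite extensions $L/K$ are taken inside $\Kb$, and need not be separable. For such an $L$ we write $k_L$ for its field of constants, $C_L$ for the associated smooth projective curve over $k_L$, and $g_L$ for its genus. Degrees of places and of vector bundles on $C_L$ are measured over $k_L$. If $Q$ is a power of $p$, then $L^Q\subset L$ is the subfield of $Q$th powers.

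A variety is called simply connected if its base change to $\Kb$ is connected and has trivial \'etale fundamental group. For a proper $K$-scheme $Y$ we have $Y(\Ad_K)=\prod_vY(K_v)$, and $Y(\Ad_K)^{\Br}$ is the set of $(P_v)$ such that $\sum_v\inv_v\,\beta(P_v)=0$ for all $\beta\in\Br(Y)=H^2(Y_\et,\mathbb{G}_m)$, including those of order divisible by $p$. As in \cite{Poo10}, an adelic point lies in $Y(\Ad_K)^{\et,\Br}$ if every torsor $T\rightarrow Y$ under a finite \'etale $K$-group scheme has a twist $T'\rightarrow Y$ such that the point lifts to $T'(\Ad_K)^{\Br}$.

\section{Preliminaries on heights}\label{heights}

The results of this section are standard, but we include proofs since the uniformity of the constants will matter. We fix an integer $n\geq2$ and a finite extension $L/K$. The height of a non-zero vector $u=(u_1,\ldots,u_r)\in L^r$ is
\[ h_L(u)=\sum_w\deg(w)\max_\alpha\,(-w(u_\alpha)), \]
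the sum being over all places $w$ of $L$. This is the degree of the line bundle $\sum_\alpha\cur{O}_{C_L}u_\alpha$ on $C_L$. It is therefore a non-negative integer, it depends only on the image of $u$ in $\PP^{r-1}(L)$, and it vanishes exactly on $\PP^{r-1}(k_L)$. The height of a polynomial, or of a tuple of polynomials, is that of the vector of all its coefficients. We write $h=h_K$. The following properties will be used.
\begin{enumerate}
\item[(H1)] If $u$ is proportional to a vector of global sections of a line bundle of degree $D$, then $h_L(u)\leq D$.
\item[(H2)] If $u\in K^r$, then $h_L(u)\leq[L:K]\,h(u)$.
\item[(H3)] If the entries of $u\neq0$ are given by integer polynomials of a common multidegree $(d_1,\ldots,d_j)$ in non-zero vectors $v_1,\ldots,v_j$, then $h_L(u)\leq\sum_id_ih_L(v_i)$.
\item[(H4)] For non-zero polynomials $f,f'$ we have $h_L(ff')=h_L(f)+h_L(f')$.
\item[(H5)] There are only finitely many points of bounded height in $\PP^n(L)$.
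\end{enumerate}
Here (H3) is the ultrametric inequality, (H4) is Gauss's lemma, and (H5) holds because $k_L$ is finite.

\begin{lemma}\label{genus}
Let $x\in\PP^n(\Kb)$ and let $L=K(x)$ be its field of definition. Then $g_L\leq[L:K]\,(g+h_L(x))$.
\end{lemma}

\begin{proof}
After permuting coordinates, write $x=(1:y_1:\cdots:y_n)$, and put $H=h_L(x)$. Set $L_0=Kk_L$ and $L_i=L_{i-1}(y_i)$. These fields all have constant field $k_L$, we have $L_n=L$, and $L_0$ has genus $g$. Let $g_i$ be the genus of $L_i$ and let $\delta_i=[L_i:L_{i-1}]$.

If $y_i\notin k_L$, then $L_i$ is the compositum of $L_{i-1}$ and the rational function field $k_L(y_i)$, and
\[ [L_i:k_L(y_i)]\leq[L:k_L(y_i)]=h_L(1,y_i)\leq H. \]
Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti09} says that a compositum of two subfields of indices $a,a'$ and genera $\gamma,\gamma'$ has genus at most $a\gamma+a'\gamma'+(a-1)(a'-1)$. Thus $g_i\leq\delta_ig_{i-1}+(\delta_i-1)H$, that is,
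\[ g_i+H\leq\delta_i(g_{i-1}+H). \]
This also holds trivially if $y_i\in k_L$. Since $\prod_i\delta_i\leq[L:K]$, the lemma follows.
\end{proof}

\begin{lemma}\label{bezout}
Let $f_1,\ldots,f_n\in L[x_0,\ldots,x_n]$ be forms of degree $m\geq1$ with only finitely many common zeros in $\PP^n(\Kb)$, and let $y\in\PP^n(L)$ be one of these. Then
\[ h_L(y)\leq m^{n-1}\sum_{i=1}^nh_L(f_i). \]
\end{lemma}

\begin{proof}
The hypothesis implies that no $f_i$ is zero. Consider the resultant
\[ R(\xi)=\mathrm{Res}(f_1,\ldots,f_n,\xi_0x_0+\cdots+\xi_nx_n)\in L[\xi_0,\ldots,\xi_n], \]
see \cite{Dem12}. It vanishes at $\xi\in\Kb^{n+1}$ exactly when the $n+1$ forms have a common zero, and its coefficients are integer polynomials which are homogeneous of degree $m^{n-1}$ in each $f_i$. Some hyperplane misses the common zeros of the $f_i$, so $R\neq0$, and (H3) gives $h_L(R)\leq m^{n-1}\sum_ih_L(f_i)$. On the other hand $R$ vanishes wherever the linear form $\sum_jy_j\xi_j$ does, so it is divisible by this form. Hence $h_L(y)\leq h_L(R)$ by (H4).
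\end{proof}

We will apply this to forms taken from a linear system in which \emph{any} $n$ independent members meet properly. Let $S_m$ denote the space of forms of degree $m$ in $x_0,\ldots,x_n$ over $\Kb$. For $A=(A_1,\ldots,A_r)\in S_m^r$ and $\lambda\in\Kb^r$ we write $\lambda\cdot A=\sum_\alpha\lambda_\alpha A_\alpha$.

\begin{definition}
We say that $A\in S_m^r$ is \emph{non-degenerate} if, for all linearly independent $\lambda_1,\ldots,\lambda_n\in\Kb^r$, the forms $\lambda_1\cdot A,\ldots,\lambda_n\cdot A$ have only finitely many common zeros in $\PP^n(\Kb)$.
\end{definition}

The existence of such tuples follows from a well-known dimension count, compare \cite{Ben11}.

\begin{lemma}\label{nondeg}
Suppose that $r\geq n$ and $m\geq nr$. Then there is a non-zero polynomial function $P_0$ on $S_m^r$ such that every $A$ with $P_0(A)\neq0$ is non-degenerate.
\end{lemma}

\begin{proof}
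Let $B\subset S_m^n$ be the closed set of tuples whose zero locus has positive dimension. We first show that $B$ has codimension at least $m+1$. It is covered by the locally closed sets $B_1,\ldots,B_n$, where $B_i$ consists of those tuples for which $V(f_1,\ldots,f_{i-1})$ and $V(f_1,\ldots,f_i)$ both have dimension $n-i+1$. For a tuple in $B_i$, the form $f_i$ vanishes on one of the finitely many components $\Gamma$ of $V(f_1,\ldots,f_{i-1})$, and $\dim\Gamma\geq1$. Choose linear forms $a,b$ such that $a/b$ is a non-constant rational function on $\Gamma$. The forms $a^jb^{m-j}$ for $0\leq j\leq m$ are linearly independent on $\Gamma$, so vanishing on $\Gamma$ imposes at least $m+1$ linear conditions on $f_i$. Thus each $B_i$ has codimension at least $m+1$.

For linearly independent $\lambda_1,\ldots,\lambda_n$, the linear map $S_m^r\rightarrow S_m^n$ sending $A$ to $(\lambda_i\cdot A)_i$ is surjective. The tuples $(\lambda_i)$ form a variety of dimension $nr$, so the set of pairs $((\lambda_i),A)$ with $(\lambda_i\cdot A)_i\in B$ has dimension at most
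\[ nr+\dim S_m^r-(m+1)<\dim S_m^r. \]
Its projection to $S_m^r$ is therefore contained in a hypersurface.
\end{proof}

\section{Linear relations over a Frobenius subfield}\label{relations}

Let $L/K$ be a finite extension and $Q$ a power of $p$. A single equation $\sum_\alpha a_\alpha^Qu_\alpha=0$ in unknowns $a_\alpha\in L$ is equivalent to a whole system of linear equations in the $a_\alpha$. Our aim in this section is to bound the height of that system in terms of the height of $u$.

\begin{proposition}\label{frob}
Let $u\in L^r$ be non-zero, and let $s$ be the dimension of the $L^Q$-span of its entries. Then there are linearly independent vectors $\lambda_1,\ldots,\lambda_s\in L^r$ with
\[ h_L(\lambda_i)\leq s\left(\frac{h_L(u)}{Q}+g_L\right) \]
such that, for $a\in L^r$, we have $\sum_\alpha a_\alpha^Qu_\alpha=0$ if and only if $\lambda_i\cdot a=0$ for all $i$.
\end{proposition}

\begin{proof}
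Reorder so that $u_1,\ldots,u_s$ is a basis of the span, and write
\[ u_\alpha=\sum_{i=1}^s\lambda_{i\alpha}^Qu_i,\qquad\lambda_{i\alpha}\in L. \]
The vectors $\lambda_i=(\lambda_{i\alpha})_\alpha$ are linearly independent, because the first $s$ columns of $(\lambda_{i\alpha})$ form the identity matrix. Moreover
\[ \sum_\alpha a_\alpha^Qu_\alpha=\sum_{i=1}^s(\lambda_i\cdot a)^Qu_i, \]
which proves the stated equivalence.

To bound the heights, let $\Phi:C_L\rightarrow C_L$ be the $Q$-power absolute Frobenius and let $\cur{L}=\sum_\alpha\cur{O}_{C_L}u_\alpha$, a line bundle of degree $h_L(u)$. Then $\Phi_*\cur{L}$ is a vector bundle whose generic fibre is $L$, with $a\in L$ acting as multiplication by $a^Q$. The $u_\alpha$ are global sections of $\Phi_*\cur{L}$, and they generate a locally free subsheaf $\cur{E}$ of rank $s$. In $\det\cur{E}$ we have
\[ \lambda_{i\alpha}\cdot(u_1\wedge\cdots\wedge u_s)=u_1\wedge\cdots\wedge u_{i-1}\wedge u_\alpha\wedge u_{i+1}\wedge\cdots\wedge u_s. \]
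Thus $\lambda_i$ is proportional to a vector of global sections of $\det\cur{E}$, and $h_L(\lambda_i)\leq\deg\cur{E}$ by (H1).

A curve over a finite field has line bundles of every degree \cite[Corollary 5.1.11]{Sti09}, so we may choose one, $\cur{M}$, of degree $\lfloor h_L(u)/Q\rfloor+1$. By the projection formula
\[ H^0(C_L,\cur{E}\otimes\cur{M}^{-1})\subset H^0(C_L,\Phi_*\cur{L}\otimes\cur{M}^{-1})=H^0(C_L,\cur{L}\otimes\cur{M}^{-Q})=0, \]
the last line bundle having negative degree. Riemann--Roch now gives
\[ \deg\cur{E}-s\deg\cur{M}+s(1-g_L)\leq0, \]
and so $\deg\cur{E}\leq s(\lfloor h_L(u)/Q\rfloor+g_L)$.
\end{proof}

\begin{remark}
When $g_L\geq2$ the bound on $\deg\cur{E}$ is a weak form of the stability of Frobenius direct images of line bundles, for which see \cite{LP08} and \cite{Sun08}.
\end{remark}

\section{A Bertini theorem for points of low degree}\label{bert}

We now construct smooth hypersurfaces whose points of low degree all lie on a given subscheme. The hypothesis on the subscheme is the one introduced in \cite{KA79}, and it will only be used to ensure smoothness.

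\begin{definition}\label{adm}
Let $Z\subset\PP^n_K$ be a closed subscheme. For $\epsilon\geq0$ let $Z_\epsilon\subset Z(\Kb)$ be the locally closed set of points at which the Zariski tangent space of $Z_{\Kb}$ has dimension $\epsilon$. We call $Z$ \emph{admissible} if $\dim Z_\epsilon+\epsilon<n$ whenever $Z_\epsilon\neq\emptyset$.
\end{definition}

For the rest of this section we fix an admissible $Z\subset\PP^n_K$ and an integer $\delta\geq1$. We also fix:
\begin{itemize}
\item an element $t\in K\setminus K^p$;
\item a power $Q$ of $p$ with $Q\geq n\delta$;
\item an integer $e_0\geq1$ and forms $G_1,\ldots,G_J$ over $K$, of degree $e_0-1$, which generate the ideal sheaf of $Z$;
\item the integers $r=n(n+1)^2J$ and $m=nr$, and a polynomial $P_0$ on $S_m^r$ as in Lemma \ref{nondeg}.
\end{itemize}
None of these depends on the degree $d$ of the hypersurface to be constructed. Given $d\geq e_0+mQ$, write
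\[ d=e+mQN,\qquad e_0\leq e<e_0+mQ,\quad N\geq1. \]
Let $\varphi=(\varphi_1,\ldots,\varphi_r)$ be the list, with repetitions, of the forms
\[ t^i\,G_j\,x_a\,x_b^{e-e_0}\qquad(0\leq i<n,\;\;1\leq j\leq J,\;\;0\leq a,b\leq n). \]
These have degree $e$. Their non-zero coefficients are the products of the $t^i$ with those of the $G_j$, so $h(\varphi)$ does not depend on $d$. For $A\in S_m^r$ we set
\[ F_A=\sum_{\alpha=1}^r\varphi_\alpha(x_0,\ldots,x_n)\,A_\alpha(x_0^N,\ldots,x_n^N)^Q. \]
This is a form of degree $d$, and the subscheme $X_A$ that it defines contains $Z$. The main estimate is the following.

\begin{proposition}\label{ineq}
There is a constant $c$, independent of $d$, with the following property. Let $A\in S_m^r$ be non-degenerate with coefficients in $K$, and let $L/K$ be a finite extension of inseparable degree at most $\delta$. Then every $x\in X_A(L)\setminus Z(L)$ satisfies
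\[ N\,h_L(x)\leq c\,\Bigl(h_L(x)+g_L+[L:K]\bigl(1+h(A)\bigr)\Bigr). \]
\end{proposition}

\begin{proof}
We first check that $1,t,\ldots,t^{n-1}$ are linearly independent over $L^Q$. If $t\in L^{p^j}$, then $L$ contains the purely inseparable extension $K(t^{1/p^j})$ of degree $p^j$, so $p^j\leq\delta$. Take $j$ maximal and put $\tau=t^{1/p^j}$. Then $\tau\notin L^p$, so $\tau$ has degree $Q$ over $L^Q$. As $t^i=\tau^{ip^j}$ and $(n-1)p^j<Q$, the independence follows.

Choose homogeneous coordinates for $x$ in $L$, and put
\[ u=(\varphi_1(x),\ldots,\varphi_r(x)),\qquad y=(x_0^N,\ldots,x_n^N). \]
Since $x\notin Z(L)$, there are $j$ and $b$ for which $z=G_j(x)\,x_b^{e-e_0+1}$ is non-zero. The elements $z,tz,\ldots,t^{n-1}z$ all occur among the entries of $u$, so these entries span a space of dimension at least $n$ over $L^Q$. The equation $F_A(x)=0$ reads
\[ \sum_\alpha A_\alpha(y)^Qu_\alpha=0. \]
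By Proposition \ref{frob} there are therefore linearly independent $\lambda_1,\ldots,\lambda_n\in L^r$ such that $(\lambda_i\cdot A)(y)=0$ for all $i$, and
\[ h_L(\lambda_i)\leq r\bigl(h_L(u)+g_L\bigr)\leq r\bigl(e\,h_L(x)+h_L(\varphi)+g_L\bigr), \]
where the second inequality is (H3). The $\lambda_i$ remain independent over $\Kb$ and $A$ is non-degenerate, so Lemma \ref{bezout} applies to the forms $\lambda_i\cdot A$ and the point $y$. We have $h_L(y)=Nh_L(x)$, and $h_L(\lambda_i\cdot A)\leq h_L(\lambda_i)+h_L(A)$ by (H3). Hence
\[ N\,h_L(x)\leq nm^{n-1}\Bigl(r\bigl(e\,h_L(x)+h_L(\varphi)+g_L\bigr)+h_L(A)\Bigr). \]
By (H2) we may take $c=nm^{n-1}r\,(e_0+mQ+h(\varphi))$.
\end{proof}

To exploit this we need a tuple $A$ for which $X_A$ is smooth, and whose height is small compared with $N$. We begin with smoothness over $\Kb$.

\begin{lemma}\label{smooth}
For every $d\geq e_0+mQ$ there exists $A\in S_m^r$ such that $X_A$ is a smooth hypersurface.
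\end{lemma}

\begin{proof}
Let $x\in\PP^n(\Kb)$, with local ring $(\cur{O}_x,\mathfrak{m}_x)$. Choose $b$ with $x_b\neq0$ at $x$, and view forms as elements of $\cur{O}_x$ by setting $x_b=1$. Let $\rho(x)$ be the dimension of the span of the $\varphi_\alpha$ in $\cur{O}_x/\mathfrak{m}_x^2$.

If $x\notin Z(\Kb)$, then some $G_j$ is a unit at $x$, and the elements $G_jx_a$ span $\cur{O}_x/\mathfrak{m}_x^2$. Thus $\rho(x)=n+1$. If $x\in Z_\epsilon$, then the $\varphi_\alpha$ generate the ideal $I_x\subset\mathfrak{m}_x$ of $Z$, so their span is $(I_x+\mathfrak{m}_x^2)/\mathfrak{m}_x^2$ and $\rho(x)=n-\epsilon$.

Let $a_\alpha\in\Kb$ be the value of $A_\alpha(x_0^N,\ldots,x_n^N)$ at $x$. Since $Q\geq2$ is a power of $p$, we have
\[ F_A\equiv\sum_\alpha a_\alpha^Q\varphi_\alpha\pmod{\mathfrak{m}_x^2}. \]
As $\Kb$ is perfect, the vectors $(a_\alpha)$ for which the right hand side vanishes form a linear subspace of $\Kb^r$ of codimension $\rho(x)$. The linear map $A\mapsto(a_\alpha)$ is surjective, so the condition $F_A\in\mathfrak{m}_x^2$ has codimension $\rho(x)$ in $S_m^r$.

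Now $\PP^n(\Kb)$ is the union of the complement of $Z$ and the sets $Z_\epsilon$. By admissibility, on each of these strata $\rho$ is strictly larger than the dimension of the stratum. The closed set of pairs $(x,A)$ with $F_A\in\mathfrak{m}_x^2$ therefore has dimension less than $\dim S_m^r$, and cannot surject onto $S_m^r$.
\end{proof}

Let $T\subset\PP^n(\Kb)$ be the set of points which are defined over an extension of the \emph{finite} field $k$ of degree at most $\delta$, and which do not lie on $Z$. This is a finite set, independent of $d$.

\begin{lemma}\label{small}
There is a constant $c'$ such that, for every $d\geq e_0+mQ$, there exists a non-degenerate $A\in S_m^r$ with coefficients in $K$ for which $X_A$ is a smooth hypersurface disjoint from $T$, and $h(A)\leq c'\log d$.
\end{lemma}

\begin{proof}
The discriminant of a form of degree $d$ in $n+1$ variables is an integer polynomial of degree $(n+1)(d-1)^n$ in its coefficients. Over any field, it is non-zero exactly when the form defines a smooth hypersurface \cite{Dem12}. Fix homogeneous coordinates for the points of $T$ and consider the polynomial function
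\[ P(A)=P_0(A)\cdot\mathrm{Disc}(F_A)\cdot\prod_{x\in T}F_A(x) \]
on $S_m^r$. The second factor is non-zero by Lemma \ref{smooth}. Each $F_A(x)$ is a non-zero function of $A$, since some $\varphi_\alpha(x)$ is non-zero. Hence $P\neq0$. The coefficients of $F_A$ have degree at most $Q$ in those of $A$, so
\[ \deg P\leq D:=\deg P_0+Q(n+1)(d-1)^n+Q\cdot\#T. \]

Let $\nu=\lceil\log_qD\rceil$, and let $\Sigma\subset K$ be the set of polynomials in $t$ over $k$ of degree at most $\nu$. Since $t$ is transcendental over $k$, this set has $q^{\nu+1}>D$ elements. A non-zero polynomial of degree at most $D$ cannot vanish whenever all its variables lie in $\Sigma$, so there is an $A$ with coefficients in $\Sigma$ and $P(A)\neq0$. It satisfies $h(A)\leq\nu\,h(1,t)$, and $\nu=O(\log d)$.
\end{proof}

We can now prove the Bertini theorem.

\begin{theorem}\label{bertini}
Let $n\geq2$, let $Z\subset\PP^n_K$ be an admissible closed subscheme, and let $\delta\geq1$. For every sufficiently large $d$ there is a smooth hypersurface $X\subset\PP^n_K$ of degree $d$, containing $Z$, such that:
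\begin{enumerate}
\item $X(L)=Z(L)$ for every extension $L/K$ of degree at most $\delta$;
\item $X(L)\setminus Z(L)$ is finite for every finite separable extension $L/K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c$ and $c'$ be the constants of Proposition \ref{ineq} and Lemma \ref{small}. Since $N$ grows linearly with $d$, for all large $d$ we have
\begin{equation}\label{large}
N-c(1+\delta)>c\delta\,(g+1+c'\log d).
\end{equation}
For such a $d$, choose $A$ as in Lemma \ref{small} and set $X=X_A$.

Suppose that (1) fails. Then there is a point $x\in X(\Kb)\setminus Z(\Kb)$ whose field of definition $L=K(x)$ has degree at most $\delta$ over $K$. Lemma \ref{genus} gives $g_L\leq\delta(g+h_L(x))$, and substituting this into Proposition \ref{ineq} we find
\[ \bigl(N-c(1+\delta)\bigr)\,h_L(x)\leq c\delta\,(g+1+c'\log d). \]
By \eqref{large} the non-negative integer $h_L(x)$ is less than $1$, so $x\in\PP^n(k_L)$. But $[k_L:k]\leq[L:K]\leq\delta$, so $x\in T$. This contradicts the choice of $A$.

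For (2), note that $N>c$. Proposition \ref{ineq} therefore bounds $h_L$ on $X(L)\setminus Z(L)$, and we conclude by (H5).
\end{proof}

\section{Adelic points on a grid of lines}\label{grids}

For a closed subscheme $W\subset\PP^1_K$ which is finite \'etale over $K$, we define the reduced curve
\[ Z_W=(W\times\PP^1)\cup(\PP^1\times W)\subset\PP^1_K\times_K\PP^1_K. \]
Such curves are used in \cite{HS14}, and the proposition below is a variant of an argument given there. We impose one extra condition on $W$, which allows a short direct proof that also covers Brauer classes of order divisible by $p$.

\begin{definition}
We say that $W$ is \emph{good} if $W(K_v)\neq\emptyset$ for every place $v$ of $K$, and the degrees of the closed points of $W$ have greatest common divisor $1$.
\end{definition}

The second condition says that $W$ has a zero-cycle of degree one. Thus if $W$ is good, so is $W_L$ for every finite extension $L/K$.

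\begin{proposition}\label{brauer}
Suppose that $W$ is good. Then $Z_W(\Ad_K)$ is infinite, and for every morphism $f:Z_W\rightarrow Y$ to a smooth proper $K$-scheme we have $f(Z_W(\Ad_K))\subset Y(\Ad_K)^{\Br}$.
\end{proposition}

\begin{proof}
For each $v$ the set $Z_W(K_v)$ contains a copy of $\PP^1(K_v)$, which proves the first claim. Let $(P_v)\in Z_W(\Ad_K)$, let $\beta\in\Br(Z_W)$ be the pull-back of a class on $Y$, and put
\[ \sigma=\sum_v\inv_v\,\beta(P_v)\in\Q/\Z. \]
Let $L$ be the residue field of a closed point of $W$, let $\omega\in W(L)$ be the corresponding point, and put $P=(\omega,\omega)\in Z_W(L)$.

Let $w$ be a place of $L$ above $v$. One of the two coordinates of $P_v$ lies in $W(K_v)$, and by symmetry we may suppose that $P_v=(\omega_v,z)$ with $\omega_v\in W(K_v)$. Over $L_w$, the curve $Z_W$ contains the line $\{\omega_v\}\times\PP^1$ through $P_v$ and $(\omega_v,\omega)$, and the line $\PP^1\times\{\omega\}$ through $(\omega_v,\omega)$ and $P$. For any field $F$, perfect or not, we have $\Br(\PP^1_F)=\Br(F)$, see \cite[\S5.6]{CS21}. Hence $\beta(P_v)$ and $\beta(P)$ have the same image in $\Br(L_w)$, and so
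\[ \inv_w\,\beta(P)=[L_w:K_v]\,\inv_v\,\beta(P_v). \]
Summing over all $w$ and applying the reciprocity law for $L$ gives $[L:K]\,\sigma=0$. The degrees $[L:K]$ have greatest common divisor $1$, so $\sigma=0$.
\end{proof}

It remains to find good subschemes with no points of low degree.

\begin{lemma}\label{good}
For every $\delta\geq1$ there is a good $W\subset\PP^1_K$ all of whose closed points have degree greater than $\delta$.
\end{lemma}

\begin{proof}
Choose a prime $\ell>\delta$ which does not divide $p\,[k:\F_p]$. Since $K$ has places of every sufficiently large degree, it has a place $v_0$ of degree divisible by $\ell$. By Riemann--Roch there are $f_1,f_2\in K$, regular away from $v_0$, whose poles at $v_0$ have distinct orders prime to $p$. Let $V=\F_pf_1\oplus\F_pf_2$.

Every non-zero $f\in V$ has a pole at $v_0$ of order prime to $p$. The separable polynomial
\[ \pi_f(z)=z^{p^\ell}-z-f \]
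is therefore irreducible over $K_{v_0}$, since its roots have valuation $v_0(f)/p^\ell$. Let $\pi_0\in k[z]$ be monic and irreducible of degree $\ell$; it remains irreducible over $K$. We define $W\subset\mathbb{A}^1_K$ by the product of $\pi_0$ and the $\pi_f$ for $f\in V\setminus\{0\}$. These are distinct monic irreducible separable polynomials, so $W$ is \'etale. Its closed points have degrees $\ell$ and $p^\ell$, which are coprime and greater than $\delta$.

Let $v$ be a place of $K$, with residue field $k(v)$. If $\ell$ divides $\deg v$, then $\pi_0$ has a root in $K_v$. Otherwise $v\neq v_0$, and $\ell$ does not divide $[k(v):\F_p]$. The $\F_p$-linear endomorphism $z\mapsto z^{p^\ell}-z$ of $k(v)$ then has kernel $k(v)\cap\F_{p^\ell}=\F_p$. Its image is contained in the kernel of $\mathrm{Tr}_{k(v)/\F_p}$, and so by counting is equal to it. Since $V$ is two-dimensional, there is a non-zero $f\in V$ whose value at $v$ has trace zero. Then $\pi_f$ has a simple root in $k(v)$, and hence a root in $K_v$ by Hensel's lemma.
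\end{proof}

\section{The counter-examples}\label{counter}

Fix $\delta\geq1$, choose $W$ as in Lemma \ref{good}, and embed $Z=Z_W$ in $\PP^3_K$ by the Segre embedding. Over $\Kb$, the curve $Z$ is smooth apart from finitely many nodes. In the notation of Definition \ref{adm} we have $\dim Z_1=1$ and $\dim Z_2=0$, and the other strata are empty, so $Z$ is admissible. Any point of $Z$ over a field has a coordinate in $W$, so $Z(L)=\emptyset$ whenever $[L:K]\leq\delta$. The passage from the Brauer--Manin set to its \'etale refinement is provided by the following.

\begin{lemma}\label{etale}
Let $X\rightarrow Y$ be a morphism of smooth, projective, geometrically connected $K$-varieties which induces an isomorphism on geometric fundamental groups. Suppose that $X$ contains $Z$ as a closed subscheme of the fibre over some $y\in Y(K)$. Then $Z_L(\Ad_L)\subset X_L(\Ad_L)^{\et,\Br}$ for every finite extension $L/K$.
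\end{lemma}

\begin{proof}
The hypotheses, and the goodness of $W$, are preserved by base change, so we may take $L=K$. By the homotopy exact sequence \cite[IX.6.1]{SGA1} the map $\pi_1(X)\rightarrow\pi_1(Y)$ is an isomorphism. Any torsor over $X$ under a finite \'etale $K$-group scheme is therefore pulled back from a torsor over $Y$. After twisting the latter by its fibre at $y$, this fibre acquires a rational point. The inclusion $Z\rightarrow X$ then lifts to the corresponding twist of the torsor over $X$, and we apply Proposition \ref{brauer} to this lift.
\end{proof}

\begin{theorem}\label{main}
For every sufficiently large $d$ there is a smooth surface $X\subset\PP^3_K$ of degree $d$ such that:
\begin{enumerate}
\item $X(L)=\emptyset$ for every extension $L/K$ of degree at most $\delta$;
\item $X_L(\Ad_L)^{\et,\Br}\neq\emptyset$ for every finite extension $L/K$.
\end{enumerate}
This surface is simply connected and has a zero-cycle of degree one.
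\end{theorem}

\begin{proof}
Let $X\supset Z$ be given by Theorem \ref{bertini}. If $[L:K]\leq\delta$, then $X(L)=Z(L)=\emptyset$. By the Lefschetz theorem \cite[XII.3.5]{SGA2}, a smooth ample divisor in a smooth projective variety of dimension at least three has the same geometric fundamental group as the ambient variety. Thus $X$ is simply connected, and (2) follows from Lemma \ref{etale} with $Y=\mathrm{Spec}\,K$, since $Z_L(\Ad_L)\neq\emptyset$. Finally, the diagonal embeds $W$ in $X$, and $W$ has a zero-cycle of degree one.
\end{proof}

\begin{remark}
The curve $Z$ is also admissible in $\PP^n_K$ for any $n\geq3$, so the same proof gives smooth hypersurfaces of every dimension at least two satisfying (1) and (2). For $n=4$ this is the function field analogue of the theorem of Sarnak and Wang \cite{SW95}, with no appeal to Lang's conjectures.
\end{remark}

The same construction shows that the \'etale Brauer--Manin set gives no control over $X(K)$ even when the latter is non-empty.

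\begin{corollary}
Let $S\subset\PP^3(K)$ be any finite set. For every sufficiently large $d$ there is a smooth surface $X\subset\PP^3_K$ of degree $d$ such that $X(K)=S$ and $X(\Ad_K)^{\et,\Br}$ is infinite.
\end{corollary}

\begin{proof}
Since $Z(K)=\emptyset$, the set $S$ is disjoint from $Z$, and so $Z\sqcup S$ is admissible. Apply Theorem \ref{bertini} to this subscheme, and then use Lemma \ref{etale} and Proposition \ref{brauer}.
\end{proof}

Lastly, the trivial fundamental group in Theorem \ref{main} can be replaced by that of any variety with a rational point.

\begin{corollary}
Let $Y/K$ be smooth, projective and geometrically connected, with $Y(K)\neq\emptyset$. Then there is a smooth, projective, geometrically connected surface $X'/K$ with $\pi_1(X'_{\Kb})\cong\pi_1(Y_{\Kb})$ which satisfies conditions \textup{(1)} and \textup{(2)} of Theorem \ref{main}.
\end{corollary}

\begin{proof}
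Choose $y\in Y(K)$, let $X\supset Z$ be as in the proof of Theorem \ref{main}, and identify $Z$ with $\{y\}\times Z\subset Y\times X$. By \cite[X.1.7]{SGA1} the projection $Y\times X\rightarrow Y$ is an isomorphism on geometric fundamental groups.

By \cite[Theorem 7]{KA79}, if $V$ is a smooth projective variety over an infinite field and $Z\subset V$ satisfies $\dim Z_\epsilon+\epsilon<\dim V$ whenever $Z_\epsilon\neq\emptyset$, then $Z$ lies on a smooth hypersurface section of $V$. For our curve $Z$ this applies whenever $\dim V\geq3$. Starting from $Y\times X$ and taking $\dim Y$ such sections, we reach a smooth surface $X'\supset Z$. By the Lefschetz theorem $X'$ is geometrically connected, and $X'\rightarrow Y$ is an isomorphism on geometric fundamental groups. Condition (1) holds because $X'$ maps to $X$, and condition (2) follows from Lemma \ref{etale}.
\end{proof}

\begin{thebibliography}{SGA2}

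\bibitem[Ben11]{Ben11} O.~Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France \textbf{139} (2011), 555--569.

\bibitem[Bro17]{Bro17} D.~Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 1--34.

\bibitem[CPS16]{CPS16} J.-L.~Colliot-Th\'el\`ene, A.~P\'al and A.~N.~Skorobogatov, \emph{Pathologies of the Brauer--Manin obstruction}, Math. Z. \textbf{282} (2016), 799--817.

\bibitem[CS21]{CS21} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Ergeb. Math. Grenzgeb. (3) \textbf{71}, Springer, 2021.

\bibitem[Dem12]{Dem12} M.~Demazure, \emph{R\'esultant, discriminant}, Enseign. Math. (2) \textbf{58} (2012), 333--373.

\bibitem[GV87]{GV87} A.~Garcia and J.~F.~Voloch, \emph{Wronskians and linear independence in fields of prime characteristic}, Manuscripta Math. \textbf{59} (1987), 457--469.

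\bibitem[HS14]{HS14} Y.~Harpaz and A.~N.~Skorobogatov, \emph{Singular curves and the \'etale Brauer--Manin obstruction for surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 765--778.

\bibitem[KA79]{KA79} S.~L.~Kleiman and A.~B.~Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

\bibitem[KPS22]{KPS22} S.~Kebekus, J.~V.~Pereira and A.~Smeets, \emph{Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell}, Duke Math. J. \textbf{171} (2022), 3515--3591.

\bibitem[LP08]{LP08} H.~Lange and C.~Pauly, \emph{On Frobenius-destabilized rank-$2$ vector bundles over curves}, Comment. Math. Helv. \textbf{83} (2008), 179--209.

\bibitem[MN96]{MN96} K.~Masuda and J.~Noguchi, \emph{A construction of hyperbolic hypersurface of $\PP^n(\mathbb{C})$}, Math. Ann. \textbf{304} (1996), 339--362.

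\bibitem[Poo01]{Poo01} B.~Poonen, \emph{The Hasse principle for complete intersections in projective space}, in: Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001, 307--311.

\bibitem[Poo10]{Poo10} B.~Poonen, \emph{Insufficiency of the Brauer--Manin obstruction applied to \'etale covers}, Ann. of Math. (2) \textbf{171} (2010), 2157--2169.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sko99]{Sko99} A.~N.~Skorobogatov, \emph{Beyond the Manin obstruction}, Invent. Math. \textbf{135} (1999), 399--424.

\bibitem[Sme17]{Sme17} A.~Smeets, \emph{Insufficiency of the \'etale Brauer--Manin obstruction: towards a simply connected example}, Amer. J. Math. \textbf{139} (2017), 417--431.

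\bibitem[Sti09]{Sti09} H.~Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Grad. Texts in Math. \textbf{254}, Springer, 2009.

\bibitem[Sun08]{Sun08} X.~Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008), 427--447.

\bibitem[SW95]{SW95} P.~Sarnak and L.~Wang, \emph{Some hypersurfaces in $\PP^4$ and the Hasse-principle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321} (1995), 319--322.

\bibitem[Val26]{Val26} D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, preprint (2026), arXiv:2611.33908.

\end{thebibliography}

\end{document}
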